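\documentclass[a4paper]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{booktabs}

\title{Stronger Lower Bounds on the Depth of\\ Sorting Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We prove that a sorting network on $n$ channels has at least
$\gamma\log_2 n-O(\log\log n)$ layers, where
$\gamma=\log(8/3)/\log(4/3)=3.409\ldots$
This improves the constant $3.27$ obtained by Kahale, Leighton, Ma, Plaxton,
Suel, and Szemer\'edi in 1995.
We also show that doubling the number of channels always costs at least two
further layers.
Hence, the lower bound of $10$ layers for $n\geq 17$ from
[T.~Ehlers \& M.~M\"uller. New bounds on optimal sorting networks, Proc.\ CiE 2015]
rises to $11$ layers for $n\geq 25$ and to $12$ layers for $n\geq 33$.
\end{abstract}

\section{Introduction}
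A sorting network sorts $n$ values by a sequence of compare-and-swap operations
that is fixed in advance.
Operations on disjoint channels can be executed together in one layer, so the
parallel running time of a network is its number of layers, or \emph{depth}.
We write $T(n)$ for the least depth of a sorting network on $n$ channels.
This function has been studied since the 1960s, both for individual small $n$
and asymptotically.

The exact value of $T(n)$ is known for $n\leq 17$.
The cases $n\leq 8$ are classical~\cite{Knuth}, and all later ones required
computer searches.
Parberry~\cite{Parberry} settled $9$ and $10$ channels, and Bundala and
Z\'avodn\'y~\cite{BZ} settled $11$ to $16$ channels.
Ehlers and M\"uller~\cite{EM} then proved $T(17)=10$; see also the journal
version~\cite{CCEMS}.

Subsequent progress on small networks has concerned upper bounds.
Ehlers~\cite{Ehlers} sorted $24$ inputs in $12$ layers, and Wang~\cite{Wang}
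sorted $28$ inputs in $13$ layers.
In the table of known bounds in~\cite{Wang}, the lower bound is still $10$
throughout the range $17\leq n\leq 32$.

For large $n$, Ajtai, Koml\'os, and Szemer\'edi~\cite{AKS} showed that
$T(n)=O(\log n)$, with a very large constant.
(All logarithms are binary.)
The lower bound $(2-o(1))\log n$ follows from counting permutations.
Yao~\cite{Yao} raised the constant to about $2.41$, and Kahale, Leighton, Ma,
Plaxton, Suel, and Szemer\'edi~\cite{KLMPSS} raised it to about $3.27$.
To our knowledge, this has remained the best bound since 1995.

We improve the lower bounds in both regimes.
Our main result, Theorem~\ref{thm:main}, states that for all $n\geq 2$
\[
 T(n)\;\geq\;\gamma\log n-\gamma\log\log n-17,
 \qquad\text{where}\quad
 \gamma=\frac{\log(8/3)}{\log(4/3)}=3.409\ldots
\]
Like the earlier proofs, ours measures how many ones are needed to force a one
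onto a given channel.
The new idea is to measure this in $n$ nested subnetworks at once, and to
combine the results in a nonlinear potential.

Because of its lower-order terms, this bound is only useful for large $n$.
For small $n$ we prove the recurrence $T(n)\geq T(\lceil n/2\rceil)+2$, which
carries the computer-assisted bounds of~\cite{BZ,EM} over to more channels
(Theorem~\ref{thm:small}).
Table~\ref{tbl:bounds} shows the effect for up to $32$ channels.

\begin{table}[h]
\caption{Bounds on $T(n)$. The upper bounds and the previous lower bounds are
taken from~\cite{Wang}.}
\label{tbl:bounds}
\centering
\setlength{\tabcolsep}{6pt}
\begin{tabular}{r|cccccc}
\toprule
Channels & 13--16 & 17 & 18--20 & 21--24 & 25--28 & 29--32\\
\midrule
Upper bound          & 9 & 10 & 11 & 12 & 13 & 14\\
Previous lower bound & 9 & 10 & 10 & 10 & 10 & 10\\
New lower bound      & 9 & 10 & 10 & 10 & \textbf{11} & \textbf{11}\\
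\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}
Channels are numbered $1,\dots,n$.
A \emph{comparator} $(i,j)$ with $i<j$ puts the smaller of the values on
channels $i$ and $j$ on channel $i$, and the larger on channel $j$.
A \emph{layer} is a set of comparators on pairwise disjoint channels, and a
\emph{comparator network} of depth $d$ is a sequence of $d$ layers.
It is a \emph{sorting network} if its output is nondecreasing for every input.
In a \emph{generalized} network, comparators $(i,j)$ with $i>j$ are allowed as
well.
Every generalized sorting network can be \emph{untangled} into an ordinary one
of the same depth~\cite[Exercise~5.3.4.16]{Knuth}.
Deleting the last channel of a sorting network, together with its comparators,
leaves a sorting network, so $T$ is nondecreasing.

For $x\in\{0,1\}^n$, the \emph{weight} $|x|$ is the number of ones in $x$.
Given a comparator network, $x^\ell$ denotes the vector of values after $\ell$
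layers on input $x$, and $x^\ell_i$ is its entry on channel $i$.
Vectors are compared coordinatewise.
The following standard facts are immediate by induction on $\ell$.
\begin{itemize}
\item[(F1)] $|x^\ell|=|x|$.
\item[(F2)] If $x\leq y$, then $x^\ell\leq y^\ell$.
\item[(F3)] If the last $b$ entries of $x$ are ones, then so are those of
$x^\ell$. In particular, $x^\ell=x$ if $x$ is sorted.
\end{itemize}

\section{Improved Techniques}
Sections~\ref{sec:costs} to~\ref{sec:potential} develop the tools for the
asymptotic bound, for a fixed sorting network with $n$ channels and $d$ layers.
Section~\ref{sec:two} is independent of them and provides the recurrence.

\subsection{Costs in subnetworks}\label{sec:costs}
By (F3), an input of the form $y1^{n-m}$ is affected only by the subnetwork on
the first $m$ channels.
Such inputs are among the windows that are used in~\cite{BZ,EM} to shrink SAT
encodings.
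For $0\leq\ell\leq d$ and $1\leq i\leq m\leq n$, we define the \emph{cost}
\[
 c_\ell(i,m)=\min\bigl\{\,|y| \;:\; y\in\{0,1\}^m,\ (y1^{n-m})^\ell_i=1\,\bigr\}.
\]
The choices $y=0^m$ and $y=0^{i-1}1^{m-i+1}$ give sorted inputs, so by (F3)
\begin{equation}\label{eq:trivial}
 1\leq c_\ell(i,m)\leq m-i+1 .
\end{equation}
Before the first layer, all costs equal $1$.

The next two lemmas adapt known ideas to this setting.
For $m=n$, the first is the recursion behind Yao's bound~\cite{Yao}.
The second is a fan-out argument of the kind by which Kahale et
al.~\cite{KLMPSS} strengthened that bound.

\begin{lemma}\label{lem:step}
If layer $\ell+1$ does not use channel $i$, then $c_{\ell+1}(i,m)=c_\ell(i,m)$
for all $m\geq i$.
If it contains the comparator $(i,j)$, then
\begin{align*}
 c_{\ell+1}(i,m)&=c_\ell(i,m) &&\text{for } i\leq m<j,\\
 c_{\ell+1}(j,m)&=\min\{c_\ell(i,m),\,c_\ell(j,m)\} &&\text{for } m\geq j,\\
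 c_{\ell+1}(i,m)&\leq c_\ell(i,m)+c_\ell(j,m) &&\text{for } m\geq j.
\end{align*}
\end{lemma}
\begin{proof}
The claim on unused channels is clear.
A comparator $(i,j)$ computes $x^{\ell+1}_i=x^\ell_i\wedge x^\ell_j$ and
$x^{\ell+1}_j=x^\ell_i\vee x^\ell_j$.
If $m<j$, then channel $j$ carries a one for every input $y1^{n-m}$, which gives
the first line.
The second line is immediate.
For the third, take vectors $y$ and $y'$ that attain $c_\ell(i,m)$ and
$c_\ell(j,m)$.
By (F2), the input $(y\vee y')1^{n-m}$ puts ones on both channels after $\ell$
layers.
\qed
\end{proof}

\begin{lemma}\label{lem:fanout}
For all $0\leq\ell\leq d$ and $1\leq i\leq m\leq n$, we have
\[
 c_\ell(i,m)\geq m-i+2-2^{d-\ell}.
\]
\end{lemma}
\begin{proof}
Let $c=c_\ell(i,m)$ and $f(x)=x^\ell_i$.
Some input of weight $n-m+c$ has $f=1$, and the sorted input of weight $n-i$ has
$f=0$.
Consider any of the $m-i+2-c$ integers $w$ with
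\[
 n-m+c\leq w\leq n-i+1 .
\]
By (F2), some input of weight $w$ has $f=1$, and some input of weight $w-1$ has
$f=0$.
These two inputs are joined by a walk that changes one bit at a time and
alternates between the weights $w-1$ and $w$.
The value of $f$ changes in some step of this walk.
So there are inputs $x\leq y$ of weights $w-1$ and $w$ with $f(x)\neq f(y)$.

By (F1) and (F2), the vectors $x^k$ and $y^k$ differ on exactly one channel, for
every $k$.
This channel is $i$ for $k=\ell$.
It is $n-w+1$ for $k=d$, because the network sorts.
In each layer, it either stays the same or moves to the other end of a
comparator.
At most $2^{d-\ell}$ outputs can be reached in this way from channel $i$ after
layer $\ell$, and distinct values of $w$ lead to distinct outputs.
Hence $m-i+2-c\leq 2^{d-\ell}$.
\qed
\end{proof}

\subsection{An inequality for one comparator}\label{sec:inequality}
We fix the constants
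\[
 q=\log\frac83=1.415\ldots,\qquad p=\frac1q,\qquad s=2^{-p}.
\]
They satisfy
\begin{equation}\label{eq:constants}
 s^q=\frac12,\qquad 2^{1-q}=\frac34,\qquad 1-p=\frac1\gamma .
\end{equation}
Moreover, $q<3/2$ implies $s<2^{-2/3}<2/3$.

In the next lemma, $A$ and $B$ will be quantities attached to the two channels
of a comparator, and $A'$ and $B'$ their values after the comparator.

\begin{lemma}\label{lem:inequality}
Let $A,B,A',B'\geq 0$ be real numbers with
\[
 B'\geq B \qquad\text{and}\qquad A'+B'\geq A+B-(1-s)\min\{A,B\}.
\]
Then $(A')^q+(B')^q\geq\frac34\,(A^q+B^q)$.
\end{lemma}
\begin{proof}
We first observe that, for real numbers $U\geq V\geq 0$,
\begin{equation}\label{eq:major}
 B'\geq U \ \text{ and }\ A'+B'\geq U+V
 \quad\Longrightarrow\quad (A')^q+(B')^q\geq U^q+V^q .
\end{equation}
Indeed, the convex function $z\mapsto z^q$ lies above its tangents at $U$ and
$V$, so
\begin{align*}
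 (A')^q+(B')^q-U^q-V^q&\geq qV^{q-1}(A'-V)+qU^{q-1}(B'-U)\\
 &\geq qV^{q-1}(A'+B'-U-V)\;\geq\;0 .
\end{align*}

If $B\geq A$, we apply~\eqref{eq:major} with $U=B$ and $V=sA$, and obtain
\[
 (A')^q+(B')^q\geq B^q+\tfrac12A^q\geq\tfrac34\,(A^q+B^q).
\]

Now let $A>B$.
By scaling we may assume that $A=1$ and $B=\lambda\in[0,1)$, so that
$B'\geq\lambda$ and $A'+B'\geq 1+s\lambda$.
The function
\[
 h(z)=\tfrac14z^q+\bigl(1-(1-s)z\bigr)^q-\tfrac34
\]
is convex on $[0,1]$.
By~\eqref{eq:constants} and $s<2/3$, it satisfies
\[
 h(1)=0 \qquad\text{and}\qquad h'(1)=q\Bigl(\frac14-\frac{1-s}{2s}\Bigr)<0 .
\]
Thus $h\geq 0$ on $[0,1]$, that is,
\begin{equation}\label{eq:h}
 z^q+\bigl(1-(1-s)z\bigr)^q\geq\tfrac34\,(1+z^q)\qquad\text{for }0\leq z\leq 1 .
\end{equation}
Let $\lambda_0=1/(2-s)$.
If $\lambda\geq\lambda_0$, then $U=\lambda$ and $V=1-(1-s)\lambda$ satisfy
$U\geq V\geq 0$ and $U+V=1+s\lambda$.
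The claim then follows from~\eqref{eq:major} and~\eqref{eq:h}.

If $\lambda<\lambda_0$, then convexity gives
\[
 (A')^q+(B')^q\geq 2^{1-q}(A'+B')^q\geq\tfrac34\,(1+s\lambda)^q ,
\]
so it suffices to show that
\begin{equation}\label{eq:norm}
 (1+z^q)^{1/q}\leq 1+sz\qquad\text{for }0\leq z\leq\lambda_0 .
\end{equation}
The left side is the $q$-norm of $(1,z)$ and hence convex in $z$, while the
right side is affine.
So we only have to check the endpoints.
For $z=0$ there is equality.
For $z=\lambda_0$ we have $z=1-(1-s)z=(1+sz)/2$.
The left side of~\eqref{eq:h} therefore equals $\frac34(1+sz)^q$,
and~\eqref{eq:h} turns into~\eqref{eq:norm}.
\qed
\end{proof}

\subsection{A potential for all subnetworks}\label{sec:potential}
For $t\geq 1$, let $g_t(c)=c^{-p}$ if $c\leq t$, and $g_t(c)=0$ otherwise.
We define the \emph{mass} of channel $i$ and the \emph{potential} of the network
after $\ell$ layers by
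\[
 M_\ell(i,t)=\sum_{m=i}^n g_t\bigl(c_\ell(i,m)\bigr),
 \qquad
 \Phi_\ell(t)=\Bigl(\frac1n\sum_{i=1}^n M_\ell(i,t)^q\Bigr)^{1/q}.
\]
A channel has large mass if it is cheap in many subnetworks.
A comparator can lower the potential in two ways.
It can double costs, which destroys mass, or it can distribute the mass of one
channel over two, which helps because $q>1$.
Lemma~\ref{lem:inequality} shows that combining the two is no more effective
than either one alone.

\begin{lemma}\label{lem:decay}
For $0\leq\ell<d$ and $t\geq1$, we have
$\Phi_{\ell+1}(2t)\geq 2^{-1/\gamma}\,\Phi_\ell(t)$.
\end{lemma}
\begin{proof}
Note that $g_t$ is nonincreasing, that $g_{2t}\geq g_t$, and that
$g_{2t}(2c)=s\,g_t(c)$.
Let $(i,j)$ be a comparator in layer $\ell+1$, and put
\begin{align*}
 a_m&=g_t\bigl(c_\ell(i,m)\bigr), & a'_m&=g_{2t}\bigl(c_{\ell+1}(i,m)\bigr)
   &&\text{for } i\leq m\leq n,\\
 b_m&=g_t\bigl(c_\ell(j,m)\bigr), & b'_m&=g_{2t}\bigl(c_{\ell+1}(j,m)\bigr)
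   &&\text{for } j\leq m\leq n.
\end{align*}
By Lemma~\ref{lem:step}, we have $a'_m\geq a_m$ for $i\leq m<j$.
For $m\geq j$, the same lemma yields $b'_m\geq\max\{a_m,b_m\}$ and
\[
 a'_m\geq g_{2t}\bigl(2\max\{c_\ell(i,m),c_\ell(j,m)\}\bigr)=s\min\{a_m,b_m\}.
\]
Let $A,A',B,B'$ be the sums of the $a_m,a'_m,b_m,b'_m$, respectively.
Then $B'\geq B$, and
\[
 A'+B'\geq A+B-(1-s)\sum_{m=j}^n\min\{a_m,b_m\}\geq A+B-(1-s)\min\{A,B\}.
\]
Lemma~\ref{lem:inequality} now gives
\[
 M_{\ell+1}(i,2t)^q+M_{\ell+1}(j,2t)^q
 \geq\tfrac34\bigl(M_\ell(i,t)^q+M_\ell(j,t)^q\bigr).
\]
For a channel $i$ that is unused in layer $\ell+1$, we have
$M_{\ell+1}(i,2t)\geq M_\ell(i,t)$.
Summing over all comparators and unused channels, we obtain
$\Phi_{\ell+1}(2t)^q\geq\frac34\,\Phi_\ell(t)^q$.
Finally, $(3/4)^{1/q}=2^{p-1}=2^{-1/\gamma}$ by~\eqref{eq:constants}.
\qed
\end{proof}

Lemma~\ref{lem:decay} raises the cutoff $t$ in every layer.
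The fact that the network sorts allows us to lower it again at a small loss.

\begin{lemma}\label{lem:cutoff}
For $0\leq\ell\leq d$ and $t=2^{d-\ell}$, we have
$\Phi_\ell(4t)\leq\Phi_\ell(t)+4t^{1/\gamma}$.
\end{lemma}
\begin{proof}
Fix a channel $i$.
Only those $m$ with $t<c_\ell(i,m)\leq4t$ contribute to the difference
$M_\ell(i,4t)-M_\ell(i,t)$, and each contributes less than $t^{-p}$.
By~\eqref{eq:trivial} and Lemma~\ref{lem:fanout}, every such $m$ satisfies
\[
 t<m-i+1\leq c_\ell(i,m)+t-1<5t .
\]
So there are fewer than $4t$ of them, and the difference is at most
$4t^{1-p}=4t^{1/\gamma}$.
As this holds for every $i$, the claim follows from the triangle inequality for
the $q$-norm.
\qed
\end{proof}

\subsection{Removing two layers}\label{sec:two}
Fixing some inputs to extreme values turns a sorting network into a smaller one.
This device goes back to Van Voorhis' bound on the number of
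comparators~\cite{VanVoorhis}, and Plaxton and Suel~\cite{PS} maintain sets of
mutually uncompared values in their depth bound for shuffle-based networks.
Here we observe that half of the values can be kept uncompared for two layers.

\begin{lemma}\label{lem:two}
For $n\geq3$, we have $T(n)\geq T(\lceil n/2\rceil)+2$.
\end{lemma}
\begin{proof}
Consider a sorting network with $n$ channels and $d$ layers.
Lemma~\ref{lem:fanout} with $\ell=0$, $i=1$, and $m=n$ gives $2^d\geq n$, so
$d\geq2$.
The comparators of the first two layers form a graph on the channels.
It is a union of two matchings and therefore bipartite.
Hence there is a set $S$ of $k=\lceil n/2\rceil$ channels, no two of which are
joined by a comparator in these layers.

We place arbitrary real numbers $z_1,\dots,z_k$ on the channels in $S$.
A channel $j\notin S$ receives $+\infty$ if the first layer contains a
comparator $(i,j)$ with $i\in S$, and it receives $-\infty$ otherwise.
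The first layer then leaves every finite value on its channel.
By the choice of $S$, no comparator in the first two layers receives two finite
values.

Whether a channel carries $-\infty$, a finite value, or $+\infty$ after a given
layer does not depend on $z_1,\dots,z_k$.
We may therefore follow the finite values along $k$ fixed \emph{tracks}.
At a comparator with exactly one finite input, the track continues on the
channel that receives this value.
Everywhere else, tracks stay on their channels.
Number the tracks in the order of the channels on which they end.
The comparators with two finite inputs now form a generalized network on the $k$
tracks.
It sorts every input $z_1,\dots,z_k$, and its first two layers are empty.
Deleting these layers and untangling shows that $T(k)\leq d-2$.
\qed
\end{proof}

\section{Obtaining new lower bounds}
\subsection{Many channels}
Consider a sorting network with $n\geq2$ channels and $d$ layers, and put
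\[
 t_\ell=2^{d-\ell},\qquad u_\ell=\frac{\Phi_\ell(t_\ell)}{t_\ell^{1/\gamma}}
 \qquad\text{for }0\leq\ell\leq d .
\]
Since $4t_{\ell+1}=2t_\ell$, Lemmas~\ref{lem:cutoff} and~\ref{lem:decay} show for
$\ell<d$ that
\[
 \Phi_{\ell+1}(t_{\ell+1})
 \;\geq\;\Phi_{\ell+1}(2t_\ell)-4t_{\ell+1}^{1/\gamma}
 \;\geq\;2^{-1/\gamma}\,\Phi_\ell(t_\ell)-4t_{\ell+1}^{1/\gamma}.
\]
Dividing by $t_{\ell+1}^{1/\gamma}=2^{-1/\gamma}\,t_\ell^{1/\gamma}$ gives
$u_{\ell+1}\geq u_\ell-4$.
Thus
\begin{equation}\label{eq:telescope}
 u_0\leq u_d+4d .
\end{equation}

Before the first layer all costs equal $1$, so $M_0(i,t_0)=n-i+1$.
The $q$-th power mean of these numbers is at least their average, and hence
\[
 u_0\geq\frac{n+1}{2}\,2^{-d/\gamma}.
\]
After the last layer we have $t_d=1$, and $c_d(i,m)=m-i+1$
by~\eqref{eq:trivial} and Lemma~\ref{lem:fanout}.
So only the term $m=i$ contributes to $M_d(i,1)$.
Every channel therefore has mass $1$, and $u_d=1$.
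Now~\eqref{eq:telescope} yields $n+1\leq(8d+2)\,2^{d/\gamma}$.

It remains to solve for $d$.
If $d\leq\gamma\log n$, then $8d+2\leq(8\gamma+2)\log n<30\log n$, and so
\[
 d\geq\gamma\,(\log n-\log\log n-\log30).
\]
If $d>\gamma\log n$, this inequality holds trivially.
As $\gamma\log30<17$, we have proved our main result.

\begin{theorem}\label{thm:main}
Let $\gamma=\log(8/3)/\log(4/3)=3.409\ldots$
Every sorting network with $n\geq2$ channels and $d$ layers satisfies
$n+1\leq(8d+2)\,2^{d/\gamma}$.
In particular,
\[
 T(n)\;\geq\;\gamma\log n-\gamma\log\log n-17 .
\]
\end{theorem}

\subsection{Few channels}
We use two published computer-assisted results: $T(13)\geq9$, due to Bundala and
Z\'avodn\'y~\cite{BZ}, and $T(17)\geq10$, due to Ehlers and M\"uller~\cite{EM}.
For every integer $a\geq1$, Lemma~\ref{lem:two} gives $T(2a+1)\geq T(a+1)+2$.
Applying this $k$ times, starting from $a=12$ and from $a=16$, and recalling that
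$T$ is nondecreasing, we obtain the following.

\begin{theorem}\label{thm:small}
For every integer $k\geq0$, a sorting network on more than $12\cdot2^k$ channels
has at least $9+2k$ layers, and a sorting network on more than $16\cdot2^k$
channels has at least $10+2k$ layers.
In particular, $11$ layers are necessary for $n\geq25$, $12$ layers for
$n\geq33$, $13$ layers for $n\geq49$, and $14$ layers for $n\geq65$.
\end{theorem}

\section{Limits of the method}
The gain over~\cite{KLMPSS} comes from the exponent $q>1$.
If one simply averages the masses and treats $p$ as a free parameter, then the
proof of Lemma~\ref{lem:decay} gives the factor $(1+2^{-p})/2$.
This matches the factor $2^{p-1}$ needed for Lemma~\ref{lem:cutoff} when $2^p$ is
the golden ratio, and one recovers the constant $1/(1-p)\approx3.27$.
With our exponents, Lemma~\ref{lem:inequality} is tight in two different cases,
namely for $(A,B,A',B')=(1,1,s,1)$ and for
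$(A,B,A',B')=(1,0,\frac12,\frac12)$.

We have not determined the optimal constant in front of $\log n$.
The known upper bounds remain far above $\gamma\log n$, and we do not claim that
$\gamma$ is optimal.
Our results also leave open whether $T(n)$ equals $10$ or $11$ for
$18\leq n\leq20$.

\begin{thebibliography}{99}

\bibitem{AKS}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
\newblock Sorting in $c\log n$ parallel steps.
\newblock \emph{Combinatorica}, 3:1--19, 1983.

\bibitem{BZ}
D.~Bundala and J.~Z\'avodn\'y.
\newblock Optimal sorting networks.
\newblock In \emph{Proc.\ LATA 2014}, LNCS 8370, pages 236--247. Springer, 2014.
\newblock arXiv:1310.6271.

\bibitem{CCEMS}
M.~Codish, L.~Cruz-Filipe, T.~Ehlers, M.~M\"uller, and P.~Schneider-Kamp.
\newblock Sorting networks: to the end and back again.
\newblock \emph{J.\ Comput.\ Syst.\ Sci.}, 104:184--201, 2019.
\newblock arXiv:1507.01428.

\bibitem{Ehlers}
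T.~Ehlers.
\newblock Merging almost sorted sequences yields a 24-sorter.
\newblock \emph{Inf.\ Process.\ Lett.}, 118:17--20, 2017.

\bibitem{EM}
T.~Ehlers and M.~M\"uller.
\newblock New bounds on optimal sorting networks.
\newblock In \emph{Proc.\ CiE 2015}, LNCS 9136, pages 167--176. Springer, 2015.
\newblock arXiv:1501.06946.

\bibitem{KLMPSS}
N.~Kahale, T.~Leighton, Y.~Ma, C.~G. Plaxton, T.~Suel, and E.~Szemer\'edi.
\newblock Lower bounds for sorting networks.
\newblock In \emph{Proc.\ STOC 1995}, pages 437--446. ACM, 1995.

\bibitem{Knuth}
D.~E. Knuth.
\newblock \emph{The Art of Computer Programming, Vol.~3: Sorting and Searching}.
\newblock Addison-Wesley, 2nd edition, 1998.

\bibitem{Parberry}
I.~Parberry.
\newblock A computer-assisted optimal depth lower bound for nine-input sorting
networks.
\newblock \emph{Math.\ Syst.\ Theory}, 24:101--116, 1991.

\bibitem{PS}
C.~G. Plaxton and T.~Suel.
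\newblock A lower bound for sorting networks based on the shuffle permutation.
\newblock \emph{Math.\ Syst.\ Theory}, 27:491--508, 1994.

\bibitem{VanVoorhis}
D.~C. Van~Voorhis.
\newblock An improved lower bound for sorting networks.
\newblock \emph{IEEE Trans.\ Comput.}, C-21:612--613, 1972.

\bibitem{Wang}
C.~Wang.
\newblock Depth-13 sorting networks for 28 channels.
\newblock arXiv:2511.04107, 2025.

\bibitem{Yao}
A.~C. Yao.
\newblock Bounds on selection networks.
\newblock \emph{SIAM J.\ Comput.}, 9:566--582, 1980.

\end{thebibliography}

\end{document}
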